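# On the mod $p$ cohomology of $\mathrm{GL}_n$ at reducible Galois representations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a vanishing theorem for the generic part of the mod $p$ cohomology of $\mathrm{GL}_n$ over a CM field which does not require the associated Galois representation to be irreducible. A class of low degree gives rise to an Eisenstein congruence on $U(n,n)$ that persists along every family of tame twists, and we show that no such congruence exists.

## 1. Introduction

### 1.1. Context

Modularity lifting arguments need to know in which cohomological degrees a residual representation $\bar r$ can occur. For Shimura varieties, this is governed by a genericity condition rather than by irreducibility. Dotto and Thorne [DT] use this for Shimura curves: $H^0$ and $H^2$ vanish at a reducible $\bar r$ unless it is a twist of $1\oplus\epsilon^{-1}$. For $U(n,n)$, Caraiani–Scholze [CS] and Koshikawa [Kos] show that no generic representation occurs below the middle degree.

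Much less is known for the locally symmetric spaces $X_K$ of $\mathrm{GL}_n$ over a CM field $F$. Let $f=[F^+:\mathbb Q]$. Then $\dim X_K=n^2f-1$, and cusp forms contribute to the degrees in $[q_0,q_0+l_0]$, where
$$q_0=\tfrac12(n^2-n)f,\qquad l_0=nf-1.$$
Calegari and Geraghty [CG] conjecture that an irreducible $\bar r$ occurs only in these degrees.

For reducible generic $\bar r$, one should still expect vanishing below $q_0$. There is now an additional difficulty, because the Borel–Serre boundary has cohomology at $\bar r$ far below $q_0$. In characteristic $0$, the analytic theory of Eisenstein series shows that these classes do not extend to $X_K$. That argument is not available for torsion classes.

### 1.2. Results of this paper

Let $\bar r:G_F\to \mathrm{GL}_n(\overline{\mathbb F}_p)$ be continuous and semisimple. As in [CS], we say that $\bar r$ is *generic* at a prime $\ell\ne p$ if $\ell$ splits completely in $F$ and, for each $w\mid\ell$, the representation $\bar r$ is unramified at $w$ with Frobenius eigenvalues satisfying $\alpha_a\ne\ell\alpha_b$ for $a\neq b$. We call $\bar r$ generic if there is such a prime. By the Chebotarev density theorem there are then infinitely many.

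Define
$$\theta(\bar r)=\min_W\ \frac{\sum_{v\mid\infty}\dim W^{c_v}}{f\dim W},$$
where $W$ runs over the irreducible constituents of $\operatorname{Ind}_{G_F}^{G_{F^+}}(\bar r\otimes\bar r^c)$. The set of constituents is stable under twisting by the quadratic character of $F/F^+$, so $\theta(\bar r)\le 1/2$. For a set $S$ of $p$-adic places of $F^+$, put $f_S=\sum_{v\in S}[F_v^+:\mathbb Q_p]$. Finally, let
$$q(\bar r)=n^2\max\{f_S: f_S\le\theta(\bar r)f\}.$$

**Theorem 1.2.1.** Let $n\ge2$, let $F$ be a CM field containing an imaginary quadratic field $F_0$, and let $p$ be an odd prime that splits in $F_0$. Let $\bar r:G_F\to \mathrm{GL}_n(\overline{\mathbb F}_p)$ be continuous, semisimple and generic. Let $K$ be a neat level, and let $V$ be a finitely generated $\mathcal O$-module with a continuous action of $K_p$. Then
$$H^i(X_K,V)_{\bar r}=0\ \text{ for } i<q(\bar r),\qquad H^i_c(X_K,V)_{\bar r}=0\ \text{ for } i>\dim X_K-q(\bar r).$$

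The number of constituents of $\bar r$, their multiplicities, and the behaviour of $\bar r$ above $p$ are all arbitrary. The next corollary makes the range explicit.

**Corollary 1.2.2.** In Thm. 1.2.1, write $\bar r=\bigoplus_a\bar r_a$ with $\bar r_a$ irreducible, and let $\kappa=\min_a\dim\bar r_a$. Suppose that $p$ splits completely in $F$, and that the field $L$ cut out by $\bigoplus_a\operatorname{ad}\bar r_a$ satisfies $L\cap L^c=F$. Then
$$H^i(X_K,V)_{\bar r}=0\quad\text{for}\quad i<n^2\Big\lfloor\frac{(\kappa-1)f}{2\kappa}\Big\rfloor .$$

For example, let $\bar r$ have two constituents of dimension $n/2$, and suppose that $n\mid f$. The bound is then $q_0-nf/2$, while the boundary can have cohomology at $\bar r$ in half this degree.

The second assertion of the theorem constructs Eisenstein classes integrally.

**Corollary 1.2.3.** In Thm. 1.2.1, the map $H^i(X_K,V)_{\bar r}\to H^i(\partial X_K,V)_{\bar r}$ is surjective for $i=\dim X_K-q(\bar r)$ and bijective for larger $i$.

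In these degrees, every integral boundary class at $\bar r$, torsion or not, therefore extends to $X_K$ with no denominator.

These results fall short of the expectation in §1.1. In the reducible case, the bound of Cor. 1.2.2 is smaller than $q_0$. Moreover $q(\bar r)=0$ if $\bar r$ has a one-dimensional constituent, so we obtain nothing for reducible representations of rank $2$. We do not prove a new modularity theorem.

### 1.3. Methods

Put $d=n^2f$, the complex dimension of the Shimura varieties for $U(n,n)$. Suppose that $\bar r$ occurs in a degree $i<n^2f_S$.

We first show that the class becomes interior at a deeper level. The proof restricts to apartments of the Tits building and uses Whittaker vectors to separate the chambers. This step removes the need to assume that the boundary cohomology of $X_K$ vanishes at $\bar r$.

Poincaré duality and the cohomology of the unipotent radical at $S$ then give a class of degree $d-1$ on the boundary for $U(n,n)$. Using a global unit, we arrange that its cup product with a congruence class of degree $1$ is non-zero. The theorem of [CS, Kos] forces a congruence with cusp forms that are ordinary at the $p$-adic places outside $S$. The same holds after twisting by any tamely ramified character with values in $k[T]/(T^m)$.

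Ribet's method turns these congruences into Selmer classes. If $f_S\le\theta(\bar r)f$, we can choose the twist so that the Selmer groups have exponent bounded independently of $m$. This gives a contradiction for large $m$.

### 1.4. Related works

Our starting point is the idea in [DT] of replacing the $p$-adic families of Skinner–Wiles by families ramified at a bounded number of tame places. There the purpose is to make the reducible locus small in a deformation space. Here it is to move a reducible point away from the cuspidal locus.

The shifting of degrees on the Siegel boundary, and the use of a regular weight to exclude reducible lifts, come from [ACC+]. Siegel-ordinary parts are used in this setting in [CN]. Those papers concern local-global compatibility at non-Eisenstein ideals; Eisenstein ideals enter that problem in [AHTW]. Section 5 adapts the method of Ribet [Rib] and Wiles [Wil], in the form given in [BC]. The pairing in Section 3 is a tame version of the Bockstein height pairing of [Nek]. The cycles in Section 2 are generalised modular symbols [AB].

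The earlier results that we know on low-degree torsion for general $n$ cover ranges linear in $n$; see for example [ABFG]. If $\bar r$ is irreducible and $2n\mid(n-1)f$, then Cor. 1.2.2 gives the range conjectured in [CG]. Our subject here is the reducible case.

### 1.5. Structure of this paper

Section 2 treats the boundary of $X_K$, and Section 3 constructs the tame twists. Section 4 produces the Eisenstein congruence, and Section 5 bounds its depth. The results of §1.2 are deduced in Section 6.

### 1.6. Notation

We write $\mathcal O$ for the ring of integers of a finite extension of $\mathbb Q_p$, enlarged when necessary, and $k$ for its residue field. We put $A_m=k[T]/(T^m)$.

Frobenius elements are geometric, and correspond to uniformizers under the Artin map. We use that map to view Galois characters as Hecke characters. The cyclotomic character $\epsilon$ has Hodge–Tate weight $-1$.

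Let $S_p$ be the set of $p$-adic places of $F^+$. Each of them splits in $F$; we fix a place above it and denote it by the same letter. For $S\subset S_p$ we put $S'=S_p\setminus S$.

Let $X$ be the quotient of $\mathrm{GL}_n(F\otimes\mathbb R)$ by the product of $\mathbb R^\times$ and a maximal compact subgroup. We set
$$X_K=\mathrm{GL}_n(F)\backslash\big(X\times \mathrm{GL}_n(\mathbb A_F^\infty)/K\big).$$
For neat $K$ this is an orientable manifold of dimension $d-1$. At unramified places $w$ we have the Hecke polynomial $P_w(Y)=\sum_j(-1)^jq_w^{j(j-1)/2}T_{w,j}Y^{n-j}$. A subscript $\bar r$ denotes the sum of the localizations at those maximal ideals for which $P_w(Y)\equiv\det(Y-\bar r(\mathrm{Frob}_w))$ for almost all $w$.

Interior cohomology $H^*_!$ is the image of $H_c^*$ in $H^*$. Equivalently, it is the kernel of restriction to the boundary.

## 2. Generic classes become interior

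### 2.1. Statement of main result

In this section, cohomology has coefficients in $\overline{\mathbb F}_p$. We write $G=\mathrm{GL}_n$ and $\mathbb A^\infty=\mathbb A_F^\infty$.

**Proposition 2.1.1.** Let $w\nmid p$ be a place with $K=K^wG(\mathcal O_{F_w})$. Let $x\in H^i(X_K)$ be an eigenvector for the operators $T_{w,j}$, and suppose that the roots of $P_w$ satisfy $\alpha_a\neq q_w\alpha_b$ for $a\ne b$. Then the pullback of $x$ to $X_{K'}$ is interior for some open subgroup $K'\subset K$.

### 2.2. The boundary at infinite level

Let $\mathcal T$ be the Tits building of $G$ over $F$. By [BS], the inclusion of the boundary is homotopy equivalent, compatibly with the action of $G(\mathbb A^\infty)$ on the tower, to the projection
$$Y_K=G(F)\backslash\big(X\times\mathcal T\times G(\mathbb A^\infty)/K\big)\longrightarrow X_K .$$
Let $Y_K^{(t)}$ be the part lying over the $t$-skeleton of $\mathcal T$. For a subgroup $H\subset G$, put $Z_{H,K}=H(F)\backslash(X\times G(\mathbb A^\infty)/K)$. We write $\widetilde H$ for the direct limit of cohomology over all $K$. Then
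$$\widetilde H^i(Y^{(t)},Y^{(t-1)})=\bigoplus_P\widetilde H^{i-t}(Z_P),$$
where $P$ runs over the standard parabolic subgroups with $t+2$ blocks. By conjugation, an element of this group determines a class $x_P\in\widetilde H^{i-t}(Z_P)$ for every rational parabolic $P$ with $t+2$ blocks.

Write $P=MN$, and put
$$\Pi_M^j=\varinjlim_{K_M}H^j\big(M(F)\backslash(X\times M(\mathbb A^\infty)/K_M)\big).$$
Define $\Pi_P^j$ in the same way. The mod $p$ cohomology of arithmetic subgroups of $N(F)$ in positive degree dies in the congruence tower. Hence $\Pi^j_P\to\Pi_M^j$ is an isomorphism, and $N(\mathbb A^\infty)$ acts trivially on $\Pi^j_P$.

The group $\widetilde H^j(Z_P)$ is the smooth induction of $\Pi_P^j$. We may therefore regard $x_P$ as a function
$$x_P:N(\mathbb A^\infty)\backslash G(\mathbb A^\infty)\to\Pi_M^{i-t}$$
which is equivariant for $M(\mathbb A^\infty)$. Its value at $g$ is the pullback along $m\mapsto mg$.

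**Lemma 2.2.1.** Let $x\in\widetilde H^i(X)$ restrict to zero on $Y^{(t-1)}$, and let $(x_P)$ be a relative class lifting its restriction to $Y^{(t)}$. Let $M$ be a standard Levi subgroup with $t+2$ blocks. Then, for suitable signs,
$$\sum_{P}\pm x_P(g)=0\qquad(g\in G(\mathbb A^\infty)),$$
where $P$ runs over all parabolic subgroups with Levi factor $M$.

*Proof.* The proper parabolics containing $M$ form a $t$-sphere $\mathcal T_M\subset\mathcal T$. It is fixed pointwise by $M(F)$, and its chambers are the parabolics with Levi factor $M$.

Pull $x$ back along $Z_{M,K}\times\mathcal T_M\to Y^{(t)}_K$, and take the slant product with the reduced fundamental cycle of $\mathcal T_M$. Computed with the relative class, the result is $\sum_P\pm x_P|_{Z_M}$. On the other hand, the pullback of $x$ comes from $Z_{M,K}$, so the result is zero. ∎

### 2.3. Whittaker vectors

Let $I\subset G(\mathcal O_{F_w})$ be the group of matrices that are lower unipotent modulo $w$. Let $\psi_w:I\to\overline{\mathbb F}_p^\times$ be inflated from a character of the finite unipotent group that is non-trivial on each negative simple root subgroup. The pro-order of $I$ is prime to $p$, so taking $(I,\psi_w)$-eigenvectors is exact on smooth representations.

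**Lemma 2.3.1.** An $(I,\psi_w)$-eigenvector $x\in\widetilde H^i(X)$ restricts to zero on $Y$.

*Proof.* Suppose inductively that $x$ vanishes on $Y^{(t-1)}$. We may take $(x_P)$ to be an $(I,\psi_w)$-eigenvector. Let $P=MN$ be standard with $t+2$ blocks, and let $g\in G(\mathbb A^\infty)$ have trivial component at $w$.

Let $P_1=MN_1$ be a different parabolic with the same Levi factor. Then $P_1$ reverses the order of two adjacent blocks, so $N_1$ contains a negative simple root subgroup. Choose $u\in I\cap N_1(F_w)$ with $\psi_w(u)\ne1$. Then
$$x_{P_1}(g)=x_{P_1}(ug)=x_{P_1}(gu)=\psi_w(u)x_{P_1}(g),$$
so $x_{P_1}(g)=0$. Lem. 2.2.1 now gives $x_P(g)=0$.

The group $G(F_w)$ is the union of the sets $P(F_w)\sigma I$, where $\sigma$ runs over permutation matrices. If $\sigma\notin M$, then $\sigma$ conjugates some negative simple root subgroup into $N$. The same calculation then gives $x_P(g\sigma)=0$. Thus $x_P=0$, and $x$ vanishes on $Y^{(t)}$. ∎

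*Proof of Prop. 2.1.1.* Suppose that the image of $x$ in $\widetilde H^i(Y)$ is non-zero. The $G(F_w)$-representation it generates has an irreducible quotient $\pi$, which contains a spherical vector with the given eigenvalues.

An irreducible representation with Iwahori-fixed vectors embeds in an unramified principal series [Vig96]. The parameters of this principal series are the $\alpha_a$, up to a common scalar. No two have ratio $q_w$, so it is irreducible [Vig98, §V] and equals $\pi$.

It follows that $\pi$ contains the space of functions on the finite flag variety, and hence a non-zero $(I,\psi_w)$-eigenvector. By exactness this lifts to an eigenvector in $\widetilde H^i(X)$ whose restriction to $Y$ is non-zero. This contradicts Lem. 2.3.1. ∎

## 3. Selmer groups of tame twists

### 3.1. Statement of main result

Let $\Sigma\supset S_p$ be a finite set of finite places of $F^+$, and fix $S\subset S_p$. Let $Q$ be a finite set of finite places disjoint from $\Sigma$. For a finite $k[G_{F^+,\Sigma\cup Q}]$-module $M$, let $H_S^*(M)$ be the cohomology of the mapping fibre of
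$$C^\bullet(G_{F^+,\Sigma\cup Q},M)\to\bigoplus_{v\in S'}C^\bullet(F_v^+,M).$$
If the local invariants at $S'$ vanish, then $H^1_S(M)$ is the group of classes that are locally trivial at $S'$.

Let $\chi:G_{F^+,\Sigma}\to k^\times$ have odd prime order $t$. Let $\mathcal W$ be a finite set of absolutely irreducible $k[G_{F^+,\Sigma}]$-modules, each satisfying the following conditions.

- (a) $H^0(F_v^+,W)=H^2(F_v^+,W)=0$ for all $v\in\Sigma$.
- (b) The eigenvalues of elements of $G_F$ on $W\otimes\chi^{-1}$ have order prime to $t$. Some $\tau\in G_{F(\zeta_{p^\infty})}$ with $\chi(\tau)\ne1$ acts on $W$ as the scalar $\chi(\tau)$.
- (c) $f_S\dim W\le\sum_{v\mid\infty}\dim W^{c_v}$.

**Proposition 3.1.1.** There is a constant $C$ with the following property. For each $m\ge2$, after enlarging $k$, there exist a set $Q$ and a character $\Theta:G_{F^+,Q}\to1+TA_m$ such that:

1. $|Q|\le C$, and the places of $Q$ have degree one over $\mathbb Q$, split in $F$, and avoid any prescribed finite set.
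2. For $W\in\mathcal W$ and $2\le m'\le m$, the group $H^1_S(W\otimes_kA_{m'}(\Theta))$ is annihilated by $T$.

### 3.2. Choice of places

Choose $N$ with $p^N\ge m$. Call $g\in G_{F(\zeta_{p^N})}$ *admissible* if $\chi(g)\ne1$. By (b), an admissible element has no eigenvalue $1$ on $W$.

We only use places with admissible Frobenius. At such a place, both the local and the unramified cohomology of $W$ vanish, so $H_S^*(W)$ does not depend on $Q$. Put $h=\dim H_S^1(W)$ and $h'=\dim H^2_S(W)$. Tate's Euler characteristic formulae, together with (a) and (c), give
$$h-h'=f_S\dim W-\sum_{v\mid\infty}\dim W^{c_v}\le0.\tag{3.1}$$

Suppose that $h>0$. Choose cocycles $x=(x_1,\dots,x_h)$ representing a basis of $H^1_S(W)$. They define an extension and its dual,
$$0\to W^h\to M\to k\to0,\qquad 0\to k(1)\to M'\to W'\to0,$$
where $M'=M^\vee(1)$ and $W'=W^\vee(1)^h$.

**Lemma 3.2.1.** For each non-zero $b\in H^1(F^+,M')$, there is an admissible $g$ with $b(g)\notin(g-1)M'$. The same holds with $k(1)$ in place of $M'$.

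*Proof.* If $g$ is admissible, then $k(1)\cap(g-1)M'=0$. Let $\bar b$ be the image of $b$ in $H^1(F^+,W')$.

Suppose first that $\bar b=0$, so that $b$ comes from $H^1(F^+,k(1))$. The group $\mathrm{Gal}(F(\zeta_{p^N})/F^+)$ is abelian, and complex conjugation acts on $k(1)$ by $-1$. Hence $b$ restricts to a non-zero homomorphism on $G_{F(\zeta_{p^N})}$. Choose $g$ outside the kernels of this homomorphism and of $\chi$. This also proves the assertion for $k(1)$.

Now suppose that $\bar b\ne0$. Let $H\subset G_{F(\zeta_{p^N})}$ be the kernel of the action on $W\oplus\chi$. The element $\tau$ is central in $G_{F^+}/H$ and acts on $W$ and $W'$ by scalars different from $1$. Restriction to $H$ is therefore injective on $H^1(F^+,W)$ and on $H^1(F^+,W')$.

In particular $\bar b(H)\ne0$. Also $x(H)$ spans $W^h$, because $W$ is absolutely irreducible and the $x_j$ are independent. Choose $u,u'\in H$ with $\langle x(u),\bar b(u')\rangle\ne0$. The commutator $z=[u,u']$ acts trivially on $M'$, and
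$$b(z)=\langle x(u'),\bar b(u)\rangle-\langle x(u),\bar b(u')\rangle\in k(1).$$
Replacing $u$ by $\tau u\tau^{-1}$ multiplies the two terms by the distinct scalars $\chi(\tau)^{-1}$ and $\chi(\tau)$. We may thus assume that $b(z)\neq0$. Since $b(z\tau)=b(z)+b(\tau)$, one of $\tau$ and $z\tau$ has the required property. ∎

By the lemma and the Chebotarev density theorem, we can choose $Q$ as in Prop. 3.1.1(1) so that restriction to the places of $Q$ is injective on $H^1(G_{F^+,\Sigma},k(1))$, and on $H^1(G_{F^+,\Sigma},M')$ for every $W$ with $h>0$. We take $C$ to be the sum of the dimensions of these groups. It is independent of $m$.

### 3.3. Proof of Prop. 3.1.1

Put $\Phi=\operatorname{Hom}(G_{F^+,Q},k)$. Its dual Selmer group vanishes, so the Greenberg–Wiles formula gives $\dim\Phi=1+|Q|-f$.

Since $\mu_p(F^+)=1$ and $q_v\equiv1\bmod p^N$ for $v\in Q$, the dual Selmer group for $\mu_{p^N}$ has no $p$-torsion, and so it also vanishes. The same formula then shows that $\operatorname{Hom}(G_{F^+,Q},\mathbb Z/p^N)$ is free over $\mathbb Z/p^N$ of rank $1+|Q|-f$. Its reduction therefore spans $\Phi$.

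We claim that cup product gives a surjection
$$\Phi\longrightarrow\operatorname{Hom}\big(H^1_S(W),H^2_S(W)\big).\tag{3.2}$$
We may assume that $h>0$. At the places of $(\Sigma\setminus S)\cup Q$, the extension $M$ has a unique splitting. Impose the following local conditions $\mathcal L$ on $M$:

- at $v\in\Sigma\setminus S$, the subspace $H^1_{\mathrm{nr}}(F_v^+,k)$;
- at $v\in S$, the preimage of $H^1_{\mathrm{nr}}(F_v^+,k)$;
- at $v\in Q$, no condition.

The dual Selmer group vanishes by the choice of $Q$, and $M$ and $M'$ have no global invariants. In the Greenberg–Wiles formula, places of the three kinds contribute $0$, $h[F_v^+:\mathbb Q_p]\dim W$ and $1$ respectively. An infinite place contributes $-1-h\dim W^{c_v}$. By (3.1),
$$\dim H^1_{\mathcal L}(M)=\dim\Phi-1+h(h-h').$$
The kernel of $H^1_{\mathcal L}(M)\to\Phi$ contains the image of $H^1_S(W)^h$, which has dimension $h^2-1$. Thus the image of $H^1_{\mathcal L}(M)$ has codimension at least $hh'$ in $\Phi$.

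This image contains the kernel of (3.2). Indeed, write $x|_{G_{F_v^+}}=da_v$ for $v\in S'$. If $\varphi$ lies in the kernel, then $x\cup\varphi=du$ for a cochain $u$ such that $u-a_v\cup\varphi$ is a coboundary at each $v\in S'$. The cocycle $(-u,\varphi)$ then defines a class in $H^1_{\mathcal L}(M)$ lifting $\varphi$. So the kernel of (3.2) has codimension at least $hh'$, which proves the claim.

Since $h\le h'$, after enlarging $k$ we can choose $\varphi\in\Phi$ whose image under (3.2) is injective for every $W\in\mathcal W$. Write $\varphi=\sum_ja_j\bar\varphi_j$, with $a_j\in k$ and $\varphi_j$ valued in $\mathbb Z/p^N$. Set
$$\Theta=\prod_j(1+a_jT)^{\varphi_j}.$$

Let $\mathcal H=H_S^1(W\otimes A_{m'}(\Theta))$. All the relevant groups $H_S^0$ vanish, so $\mathcal H[T^j]=H^1_S(W\otimes A_j(\Theta))$. For $j=2$, the connecting map $H^1_S(W)\to H^2_S(W)$ is cup product with $\pm\varphi$, which is injective. Therefore $\mathcal H[T^2]=\mathcal H[T]$, and so $T\mathcal H=0$. ∎

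## 4. An Eisenstein congruence

### 4.1. Preliminaries

We use the conventions of [ACC+, §2.2]. Let $\widetilde G=U(n,n)$ be the quasi-split unitary group over $F^+$, with Siegel parabolic $P=G\ltimes N$. The lower right block identifies $G$ with $\operatorname{Res}_{F/F^+}\mathrm{GL}_n$. At a split place $v=ww^c$, we identify $\widetilde G(F_v^+)$ with $\mathrm{GL}_{2n}(F_w)$, so that $P$ is block upper triangular.

The associated spaces $\widetilde X_{\widetilde K}$ have complex dimension $d$. Let $\widetilde{\mathbb T}$ be the $\mathcal O$-algebra of spherical Hecke operators above the primes that split in $F_0$, omitting $p$ and the primes at which the data ramify. It has Hecke polynomials $\widetilde P_w$ of degree $2n$.

**Theorem 4.1.1** ([CS, Thm. 1.1], [Kos, Thm. 1.3]). Let $\widetilde K$ be neat, and hyperspecial above a prime $\ell\neq p$ that splits completely in $F$. Let $\widetilde{\mathfrak m}\subset\widetilde{\mathbb T}$ be a maximal ideal such that, for each $w\mid\ell$, the roots of $\widetilde P_w$ modulo $\widetilde{\mathfrak m}$ satisfy $\alpha_a\ne\ell\alpha_b$ for $a\neq b$. Let $V$ be a finitely generated $\mathcal O$-module with a continuous action of $\widetilde K$ through its components at the omitted primes. Then
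$$H^i(\widetilde X_{\widetilde K},V)_{\widetilde{\mathfrak m}}=0\ \ (i<d),\qquad H_c^i(\widetilde X_{\widetilde K},V)_{\widetilde{\mathfrak m}}=0\ \ (i>d).$$

We need the version in [Kos], which has no hypothesis on the length of the residual representation. The passage from the similitude group is [CS, Lem. 2.1.1]. General coefficients follow from constant ones by the Hochschild–Serre spectral sequence and duality.

**Theorem 4.1.2** ([ACC+, Thm. 2.3.3]). A cuspidal cohomological representation $\pi$ of $\widetilde G$ of weight $\mu$ has an associated semisimple representation $\rho_\pi:G_F\to \mathrm{GL}_{2n}(\overline{\mathbb Q}_p)$ with the following properties.

1. Above primes other than $p$ where $F$ and $\pi$ are unramified, $\rho_\pi$ is unramified, with Frobenius polynomials $\widetilde P_w$. In particular $\rho_\pi^c\cong\rho_\pi^\vee\epsilon^{1-2n}$.
2. It is de Rham above $p$, with Hodge–Tate weights $\mu_{\tau,j}+2n-j$.
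3. Above every prime that splits in $F_0$, including $p$, its Frobenius-semisimple Weil–Deligne representation is $\mathrm{rec}(\pi_w\otimes|\det|^{(1-2n)/2})$.

Finally, the Siegel stratum is open in $\partial\widetilde X_{\widetilde K}$. It is a disjoint union of spaces $X^P_{K_P}$, where $K_P=P(\mathbb A^\infty)\cap g\widetilde Kg^{-1}$ and $g$ runs over $P(\mathbb A^\infty)\backslash\widetilde G(\mathbb A^\infty)/\widetilde K$. Each of these is stable under $\widetilde{\mathbb T}$.

If $K_P=K\ltimes K_N$, then $\mathrm{pr}:X^P_{K_P}\to X_K$ is a bundle of $d$-dimensional tori. On both $H^*$ and $H^*_c$, the map $\mathrm{pr}^*$ is equivariant for the unnormalized Satake homomorphism. This carries the eigenvalues of a representation $r$ to those of $r\oplus r^{c,\vee}\epsilon^{1-2n}$. See [NT, §§3, 5] and [ACC+, §§2.1–2.4].

### 4.2. A class of high degree

For the rest of Section 4 and in Section 5, let $F$, $p$ and $\bar r$ be as in Thm. 1.2.1. Assume that $\bar r$ occurs in the mod $p$ cohomology of some $X_K$. Let $i$ be the least degree in which it does so, as $K$ varies over all neat levels. Assume also that we are given $S\subsetneq S_p$ with
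$$i<n^2f_S .$$
Then $S$ and $S'$ are both non-empty, so $f\ge2$. Fix $v_1\in S$, and put $\bar s=\bar r^\vee\epsilon^{1-n}$.

**Lemma 4.2.1.** We can find the following data.

1. A finite set $\Sigma_0$ of primes, containing $p$ and the primes at which $F$ or $\bar r$ ramifies.
2. A neat principal congruence subgroup $K$, of level $\prod_v v^{r_v}$ divisible by $p$, where $v$ runs over the places of $F^+$ above $\Sigma_0$.
3. A homomorphism $\eta:K\to\mathbb F_p$ of the form $g\mapsto\Lambda\big((g_{v_1,nn}-1)/\varpi_{v_1}^{r_{v_1}}\big)$, where $\Lambda:k(v_1)\to\mathbb F_p$ is linear.
4. A class $y\in H_c^{d-2-i}(X_K,k)$ which is a generalised eigenvector for the centre and for the Hecke operators outside $\Sigma_0$, with the eigenvalues of $\bar s$. Moreover, the image $b$ of $\eta\cup y$ in $H^{d-1-i}(X_K,k)$ is a non-zero eigenvector.

*Proof.* Choose an eigenclass $x$ of degree $i$ attached to $\bar r$. By the minimality of $i$ and the Hochschild–Serre spectral sequence, $x$ stays non-zero at every deeper level. By Prop. 2.1.1, we may choose $\Sigma_0$ and $K$ so that $x$ is interior.

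Choose a unit $u\in\mathcal O_{F^+}^\times$ of infinite order with $u\cdot1_n\in K$. Increase $r_{v_1}$ to $\operatorname{ord}_{v_1}(u-1)$, and choose $\Lambda$ so that $\eta(u)\ne0$.

Let $K$ act on $k[\varepsilon]$, with $\varepsilon^2=0$, through $1+\varepsilon\eta$. The element $u$ is central in the fundamental group of each component of $X_K$, so it acts trivially on cohomology. Therefore $\varepsilon$ annihilates $H^*(X_K,k[\varepsilon])$.

If $\eta\cup x=0$, then $x$ lifts to some $\tilde x\in H^i(X_K,k[\varepsilon])$. The equation $\varepsilon\tilde x=0$ then gives $x\in\eta\cup H^{i-1}(X_K,k)_{\bar r}=0$. Hence $\eta\cup x\ne0$.

Interior cohomology satisfies Poincaré duality, which exchanges $\bar r$ and $\bar s$. So $\eta\cup-:H_!^{d-2-i}\to H_!^{d-1-i}$ is non-zero on the generalised eigenspace for $\bar s$. Choose an eigenvector $b$ in its image, and a preimage $y$ in the corresponding generalised eigenspace of $H_c^{d-2-i}$. ∎

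We now make three further choices.

- Let $\ell\notin\Sigma_0$ be a prime at which $\bar s$ is generic.
- Let $k_0$ be a finite field containing the eigenvalues of all elements of $\bar s(G_F)$, and those of the centre on $y$. Let $t>2n[F:\mathbb Q]$ be a prime not dividing $p\,|k_0^\times|$.
- Let $\psi$ be a $k$-valued Dirichlet character of order $t$ and prime conductor $q_\psi\notin\Sigma_0\cup\{\ell\}$. We require that $q_\psi$ split completely in $F$, and that $\psi(l)\ne1$ for all $l\in\Sigma_0\cup\{\ell\}$.

Such a $\psi$ exists by Kummer theory and the Chebotarev density theorem. Since $t>[F:\mathbb Q]$, the element $\psi(\mathrm{Frob}_w)$ has order $t$ for every place $w$ of $F$ above $\Sigma_0\cup\{\ell\}$. Let $\Sigma$ be the set of places above $\Sigma_0\cup\{q_\psi\}$.

### 4.3. Statement of main result

Let $Q$ be a finite set of degree one places of $F^+$ that split in $F$ and do not lie above $\Sigma_0\cup\{q_\psi,\ell\}$. Let $A=A_m$ for some $m$. Let $\Psi:G_{F^+}\to A^\times$ be a lift of $\psi$ such that $\Psi\psi^{-1}$ is unramified outside $Q$. Define representations of $G_F$ by
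$$V_1=\bar s\otimes A(\Psi),\qquad V_2=\bar s^{c,\vee}\epsilon^{1-2n}\otimes A(\Psi^{-1}).$$
Fix an embedding $\tau_1:F\to\overline{\mathbb Q}_p$ inducing $v_1$.

**Proposition 4.3.1.** There exist a finite flat reduced local $\mathcal O$-algebra $\mathbf T$, a homomorphism $\lambda:\mathbf T\to A$, and, for each point $x:\mathbf T\to\overline{\mathbb Q}_p$, a representation $\rho_x:G_{F,\Sigma\cup Q}\to \mathrm{GL}_{2n}(\overline{\mathbb Q}_p)$, with the following properties.

1. The characteristic polynomials of $\rho=(\rho_x)_x$ have coefficients in $\mathbf T$, and $\lambda$ carries them to those of $V_1\oplus V_2$.
2. Each $\rho_x$ is de Rham above $p$ and satisfies $\rho_x^c\cong\rho_x^\vee\epsilon^{1-2n}$. Its Hodge–Tate weights at $\tau_1$ are divisible by $n^2+1$.
3. Let $w$ be a place of $F$ above $S'$. Then $\rho_x|_{G_{F_w}}$ has an $n$-dimensional subrepresentation with Hodge–Tate weights $0,\dots,n-1$, on which the eigenvalues of $\mathrm{Frob}_w$ reduce into $k_0^\times\psi(\mathrm{Frob}_w)$.

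### 4.4. Proof of Prop. 4.3.1

#### 4.4.1. Level and coefficients

Define $\widetilde K=\prod_v\widetilde K_v$ as follows.

- If $v\in S'$, take the matrices congruent to $\left(\begin{smallmatrix}1_n&*\\0&1_n\end{smallmatrix}\right)$ modulo $v^{r_v}$.
- At the other places above $\Sigma_0$, take the principal congruence subgroup of level $v^{r_v}$.
- If $v\in Q$ or $v\mid q_\psi$, take the Siegel parahoric.
- Elsewhere, take the standard hyperspecial subgroup.

Then $\widetilde K\cap G=K$. The character $\Psi$ is tamely ramified, so $(\Psi\circ\det)^{-1}$ extends from $K$ to $\widetilde K$ through the Levi quotients of the parahorics. Let $V$ be $A$ with this action.

The homomorphism $\eta$ extends to $\widetilde K$ by the same formula in the last diagonal entry. Put $V'=V\otimes k[\varepsilon]$. The connecting map for $0\to V\to V'\to V\to0$ is cup product with $\pm\eta$.

For $v\in S'$, let $u_v=\operatorname{diag}(\varpi_v1_n,1_n)$ and $U_v=[\widetilde K_vu_v\widetilde K_v]$.

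#### 4.4.2. A boundary class

Let $g$ have component $\sigma=\left(\begin{smallmatrix}0&1_n\\1_n&0\end{smallmatrix}\right)$ at the places of $S'$, and component $1$ elsewhere. Let $Z=X^P_{K_P}$ be the corresponding part of the Siegel stratum. We have $K_P=K\ltimes K_N$, and $K_{P,v}$ is a principal congruence subgroup for every $v\mid p$.

Since $K$ is trivial modulo $p$, every homomorphism $K_{N,p}\to\mathbb F_p$ extends to $K_P$. These homomorphisms give classes in $H^1(Z,k)$ that generate the cohomology of each fibre of $\mathrm{pr}$. Those supported at $S$ form a space of dimension $n^2f_S\ge i+1$. Let $\xi$ be the product of $i+1$ independent ones. By the Leray–Hirsch theorem,
$$\xi\cup\mathrm{pr}^*b\ne0\quad\text{in }H^d(Z,k).\tag{4.1}$$

The function $\Psi\circ\det$ trivializes $V$ over $Z$. Extending by zero, we obtain a class
$$a=(\Psi\circ\det)\cdot\xi\cup\mathrm{pr}^*y\in H^{d-1}(\partial\widetilde X_{\widetilde K},V).$$
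Cup product with $\xi$ commutes with Hecke operators away from $S$. Let $\lambda:\widetilde{\mathbb T}\to A$ be the system of eigenvalues of $V_1\oplus V_2$, and let $\widetilde{\mathfrak m}$ be the corresponding maximal ideal. Then $a$ lies in the $\widetilde{\mathfrak m}$-part. By (4.1), the restriction of $\eta\cup a$ to $Z$ generates a free $A$-module, on which $\widetilde{\mathbb T}$ acts through $\lambda$.

We next compute $U_va$ for $v\in S'$. Put $N_0=N(\mathcal O_{F_v^+})$. The double coset defining $Z$ at $v$ is $P\sigma N_0$, and
$$P\sigma N_0u_v^{-1}=P\sigma\,u_vN_0u_v^{-1}\subset P\sigma N_0 .$$
So $U_v$ preserves classes supported on $Z$. Of the cosets $\nu u_v\widetilde K_v$, with $\nu\in N_0/u_vN_0u_v^{-1}$, only the trivial one contributes at $\sigma$. On these classes, $U_v$ is therefore pullback by the map $Z\to Z$ given by right translation by
$$\sigma u_v\sigma^{-1}=\operatorname{diag}(1_n,\varpi_v1_n).$$

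This map fixes $\xi$. It covers translation on $X_K$ by the central element $\varpi_v\in \mathrm{GL}_n(F_v)$. Thus $a$ is a generalised eigenvector for $U_v$, with eigenvalue
$$\bar\alpha_v\in k_0^\times\,\psi(\mathrm{Frob}_v)^n.\tag{4.2}$$
Let $\mathfrak n$ be the maximal ideal of $\widetilde{\mathbb T}[U_v:v\in S']$ determined by $\widetilde{\mathfrak m}$ and the $\bar\alpha_v$.

#### 4.4.3. The congruence

The ideal $\widetilde{\mathfrak m}$ satisfies the hypothesis of Thm. 4.1.1. Indeed, $V_1$ and $V_2$ are each residually generic at $\ell$. The ratio of a residual Frobenius eigenvalue on one to an eigenvalue on the other has order divisible by $t$, so it is not $\ell$.

Since $H_c^{d+1}(V)_{\mathfrak n}=0$, the class $\eta\cup a$ extends to some $\tilde b\in H^d(\widetilde X_{\widetilde K},V)_{\mathfrak n}$. Since $H^{d-1}(V)_{\mathfrak n}=0$, the map $H^d(V)_{\mathfrak n}\to H^d(V')_{\mathfrak n}$ is injective. The image of $\tilde b$ under this map is interior, because $\eta\cup a$ lies in the image of the connecting map. It follows that an element of $\widetilde{\mathbb T}$ that kills $H^d_!(V')_{\mathfrak n}$ also kills $\tilde b$. Restricting to $Z$, we obtain
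$$\operatorname{Ann}_{\widetilde{\mathbb T}}H_!^d(\widetilde X_{\widetilde K},V')_{\mathfrak n}\subset\ker\lambda.\tag{4.3}$$

Let $\mu$ be the weight with $\mu_{\tau_1,j}=n^2(2n-j)$ which is zero at the other embeddings of $F^+$. Let $V_\mu$ be the corresponding dual Weyl module over $\mathcal O$. The group $\widetilde K$ acts trivially on $V_\mu\otimes k$.

Let $\widetilde K'$ be the kernel of the action of $\widetilde K$ on $V'$. Then $V'$ is a quotient of a finite sum of copies of $V_\mu\otimes\mathcal O[\widetilde K/\widetilde K']$. By Thm. 4.1.1, the functor $H_c^d(-)_{\mathfrak n}$ is right exact. So $H_!^d(V')_{\mathfrak n}$ is a quotient of a finite sum of copies of
$$H=H^d_!(\widetilde X_{\widetilde K'},V_\mu)_{\mathfrak n}.$$
The same theorem shows that $H$ is $\mathcal O$-torsion-free.

Let $\mathbf T$ be the image of $\widetilde{\mathbb T}$ in $\operatorname{End}(H)$. By (4.3), $\lambda$ factors through $\mathbf T$.

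#### 4.4.4. Galois representations

Interior cohomology in characteristic $0$ is semisimple and comes from the discrete spectrum. In particular $\mathbf T$ is reduced.

A representation $\pi$ contributing to $H$ is a discrete series at the place $\tau_1$, because $\mu_{\tau_1}$ is regular [VZ]. It is therefore cuspidal, by Wallach's argument [Wal]: the exponents of a non-zero constant term of a residual representation rule out temperedness at any place. Thm. 4.1.2 now supplies the representations $\rho_x$ and proves (2). The places used in $\widetilde{\mathbb T}$ have density one in $F$, so (1) follows from the Chebotarev density theorem.

To prove (3), let $v\in S'$, and choose $\mathrm{Frob}_v$ to correspond to $\varpi_v$. For each $x$ we can choose $\pi$ so that $U_v$ has an eigenvalue $\alpha$ on $\pi_v^{\widetilde K_v}$ which lifts $\bar\alpha_v$.

By Casselman's theorem, the normalized Jacquet module of $\pi_v$ has a constituent $\pi_1\otimes\pi_2$ such that the central character of $\pi_1$ takes $\varpi_v$ to $\alpha q_v^{-n^2/2}$. Hence the semisimplified Weil representation of $\rho_x$ at $v$ has an $n$-dimensional summand on which
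$$\det\mathrm{Frob}_v=\alpha\, q_v^{n(n-1)/2}.$$

The Hodge–Tate weights at $v$ are $0,\dots,2n-1$, and $\alpha$ is a unit. So the Newton and Hodge polygons touch at $n$. The $n$ slopes of this summand are then at most $n-1$, and the remaining slopes are at least $n$.

The part of $D_{\mathrm{pst}}$ of slope at most $n-1$ is stable under monodromy and is weakly admissible. It defines a subrepresentation $U$ with weights $0,\dots,n-1$, for which
$$\det U(\mathrm{Frob}_v)=\alpha\,\epsilon(\mathrm{Frob}_v)^{-n(n-1)/2}.$$

Of the residual eigenvalues of $\rho_x(\mathrm{Frob}_v)$, exactly $n$ lie in $k_0^\times\psi(\mathrm{Frob}_v)$ and $n$ lie in $k_0^\times\psi(\mathrm{Frob}_v)^{-1}$. Suppose that $U$ contains $j$ of the first kind. By (4.2), we have $\psi(\mathrm{Frob}_v)^{2j-2n}\in k_0^\times$. Since $t>2n$, this forces $j=n$.

This proves (3) at $v$. At $v^c$, take the annihilator of $U$ under the conjugate self-duality. ∎

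## 5. Bounding the depth of the congruence

### 5.1. Statement of main result

**Proposition 5.1.1.** Apply Prop. 4.3.1 with $A=A_{2nm}$. Suppose that $T^{2n^2}$ annihilates the group of classes in
$$H^1\big(G_{F,\Sigma\cup Q},\operatorname{Hom}_A(V_1,V_2)/T^m\big)$$
that are locally trivial above $S'$. Then $m$ is bounded in terms of $F$, $\Sigma$, $\bar s$, $\psi$ and $|Q|$.

In the proof, *bounded* refers to these data. We use Shirshov's height theorem [DF] in the following form. Given $e$ and $n$, there is an $h$ with the following property. Consider an algebra, over any commutative ring, which has $e$ generators and satisfies the standard identity of degree $4n$. Then every word in the generators is a linear combination of words $u_1^{a_1}\cdots u_h^{a_h}$ of the same length, in which each $u_j$ has length at most $4n$.

### 5.2. The image algebra

Write $\Gamma=G_{F,\Sigma\cup Q}$. Let $R$ be the image of $\mathbf T[\Gamma]$ under $\rho$. It is finite over $\mathcal O$. It satisfies the standard identity of degree $4n$, by the Amitsur–Levitzki theorem.

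Let $L_1/F$ be the extension cut out by $(V_1\oplus V_2)/T$. The group $\rho(G_{L_1})$ is pro-$p$. By class field theory it has a bounded number of generators, so $R$ has a bounded number of generators as a $\mathbf T$-algebra. Every element of $R$ is integral of degree $2n$ over $\mathbf T$. By Shirshov's theorem, $R$ is spanned over $\mathbf T$ by a bounded number $g_0$ of elements.

By [Che, §1], the matrix determinant makes $R$ a Cayley–Hamilton algebra over $\mathbf T$. The base change of this determinant to $A$ agrees on $A[\Gamma]$ with the determinant of $V_1\oplus V_2$.

By Nakayama's lemma, the image $E$ of $A[\Gamma]$ in $\operatorname{End}(V_1\oplus V_2)$ is a product of matrix algebras over $A$. There is one factor for each isomorphism class of residual constituents, and $V_1$ and $V_2$ have no factor in common.

Suppose that an element of $A[\Gamma]$ vanishes in $R\otimes_{\mathbf T}A$, and let $z$ be its image in $E$. For every $z'\in E$, the product $zz'$ has characteristic polynomial $Y^{2n}$, so $(zz')^{2n}=0$. Taking $z'$ to be a matrix unit shows that every entry of $z$ has $2n$-th power zero. Each entry is therefore divisible by $T^m$.

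We obtain a surjection
$$\bar R:=R\otimes_{\mathbf T}A_m\longrightarrow\bar E:=E/T^m .$$
Let $J$ be its kernel. By the Cayley–Hamilton identity, $z^{2n}=0$ for all $z\in J$. As an $A_m$-submodule of $\bar R$, the ideal $J$ has at most $g_0$ generators. A second application of Shirshov's theorem gives
$$J^{\nu}=0\quad\text{for a bounded }\nu.\tag{5.1}$$

For $w$ above $S'$, let $e_w\in\mathbf T[\rho(\mathrm{Frob}_w)]$ be the idempotent for the eigenvalues that reduce into $k_0^\times\psi(\mathrm{Frob}_w)$. Its image in $\bar E$ is the projection onto $V_1/T^m$. By Prop. 4.3.1(3),
$$(1-e_w)\rho(\gamma)e_w=0\qquad(\gamma\in G_{F_w}).\tag{5.2}$$
Fix one such place $w_0$. Put $e_1=e_{w_0}$, $e_2=1-e_1$ and $B=e_2Re_1$.

**Lemma 5.2.1.** The $\mathbf T$-module $B$ is faithful.

*Proof.* If not, then $B$ vanishes at some point $x$, and the image of $e_1$ is a $\Gamma$-stable subspace $U$ of $\rho_x$. The semisimplified reduction of $U$ is $\bar s\otimes\psi$. So $U$ is the subrepresentation of Prop. 4.3.1(3) at both $w_0$ and $w_0^c$.

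The character $\det U$ is de Rham. Hence the sum of its Hodge–Tate weights at $\tau$ and $\tau c$ is independent of $\tau$. Above $w_0$ this sum is $n(n-1)$. At $\tau_1$ it is congruent to $n(2n-1)$ modulo $n^2+1$, by Prop. 4.3.1(2). These numbers differ by $n^2$, which is a contradiction. ∎

### 5.3. Proof of Prop. 5.1.1

Write $\bar V_j=V_j/T^m$, and put $\mathcal N=e_2(J/J^2)e_1$. By lifting matrix units, choose a splitting $\bar R/J^2=\bar E\oplus J/J^2$. For $z\in A_m[\Gamma]$, let $\bar z$ be its image in $\bar E$, and let $\delta(z)$ be its component in $\mathcal N$. The map $\delta$ is a derivation.

Let $\phi:\mathcal N\to\operatorname{Hom}(\bar V_1,\bar V_2)$ be a homomorphism of $\bar E$-bimodules. Then $\gamma\mapsto\phi(\delta(\gamma))\bar\gamma^{-1}$ is a cocycle. If it is a coboundary, then $\phi\circ\delta$ vanishes on every $z$ with $\bar z=0$. Such elements map onto $\mathcal N$, so $\phi=0$. We thus have an injection
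$$\operatorname{Hom}_{\bar E\text{-}\bar E}\big(\mathcal N,\operatorname{Hom}(\bar V_1,\bar V_2)\big)\hookrightarrow H^1\big(\Gamma,\operatorname{Hom}(\bar V_1,\bar V_2)\big).$$

For $w$ above $S'$, let $n_w$ be the component of $e_w$ in $\mathcal N$. Equation (5.2) gives $\delta(\gamma)=n_w\bar\gamma-\bar\gamma n_w$ for $\gamma\in G_{F_w}$. All the classes above are therefore locally trivial at $w$, and so they are killed by $T^{2n^2}$.

The ring $A_m$ is self-injective, and each matrix factor of $\bar E$ acts faithfully on $\bar V_1$ or on $\bar V_2$. By Morita equivalence, $T^{2n^2}\mathcal N=0$.

Now $\bar B:=B\otimes_{\mathbf T}A_m$ equals $e_2Je_1$. We have shown that
$$T^{2n^2}\bar B\subset e_2J^2e_1=(e_2Je_2)\bar B+\bar B(e_1Je_1).$$
Iterating and using (5.1), we find that $T^{2n^2\nu}\bar B=0$. Since $\bar B$ has at most $g_0$ generators, its Fitting ideal contains $T^{2n^2\nu g_0}$.

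By Lem. 5.2.1, the Fitting ideal of $B$ is zero. Fitting ideals commute with base change, so $T^{2n^2\nu g_0}=0$ in $A_m$. Hence $m\le2n^2\nu g_0$. ∎

## 6. Deduction of Thm. 1.2.1

*Proof of Thm. 1.2.1.* We first treat $H^*(X_K,k)$. Suppose that the assertion fails. Then the least degree $i$ of §4.2 satisfies $i<n^2f_S$ for some $S$ with $f_S\le\theta(\bar r)f$. Since $\theta(\bar r)\le1/2$, we have $S\ne S_p$. We may therefore make the choices of §4.2.

Put $\chi=\psi^{-2}$. Enlarging $k$, let $\mathcal W$ be the set of absolutely irreducible constituents of
$$\operatorname{Ind}_{G_F}^{G_{F^+}}\operatorname{Hom}\big(\bar s\psi,\ \bar s^{c,\vee}\epsilon^{1-2n}\psi^{-1}\big)=\operatorname{Ind}_{G_F}^{G_{F^+}}(\bar r\otimes\bar r^c)\otimes\epsilon^{-1}\chi .$$
We check the conditions of §3.1.

- The eigenvalues of elements of $G_F$ on $W\otimes\chi^{-1}$ lie in $k_0^\times$. A suitable inertia element at $q_\psi$ serves as $\tau$. This gives (b).
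- For each place $w$ of $F$ above $\Sigma$, the character $\chi$ is non-trivial on $G_{F_w}$. Hence $W$ and $W^\vee(1)$ have no local invariants. This gives (a).
- Both $\epsilon$ and the quadratic character of $F/F^+$ are totally odd, and $\chi$ is totally even. So each $W$ has the same signatures as some constituent of $\operatorname{Ind}(\bar r\otimes\bar r^c)$. Condition (c) now follows from $f_S\le\theta(\bar r)f$.

For $m\ge2$, apply Prop. 3.1.1 with $2nm$ in place of $m$, avoiding the places above $\ell$. Put $\Psi=\psi\Theta^{-1/2}$.

The module $\operatorname{Ind}\operatorname{Hom}(V_1,V_2)/T^m$ has a filtration with at most $2n^2$ graded pieces, each of the form $W\otimes A_m(\Theta)$. Its group $H^1_S$ is therefore killed by $T^{2n^2}$. By Shapiro's lemma, the hypothesis of Prop. 5.1.1 holds. Since $|Q|\le C$, that proposition bounds $m$ by a constant independent of $m$. This is a contradiction.

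So $H^i(X_K,k)_{\bar r}=0$ for all neat $K$ and all $i<q(\bar r)$. For finite $V$, the assertion follows from the Hochschild–Serre spectral sequence. The assertion for $H_c^*$ follows by Poincaré duality, because $\bar r^\vee\ep^{1-n}$ is again generic and has the same invariant $q$. Finitely generated $V$ are obtained by passing to the inverse limit. ∎

*Proof of Cor. 1.2.2.* It suffices to show that $\theta(\bar r)\ge(\kappa-1)/2\kappa$. Let $U=\bar r_a\otimes\bar r_b^c$.

Since $L\cap L^c=F$, the images of $G_{L^c}$ and $G_L$ in $\operatorname{End}(U)$ span $\operatorname{End}(\bar r_a)\otimes1$ and $1\otimes\operatorname{End}(\bar r_b^c)$ respectively. In particular $U$ is irreducible.

If $U\not\cong U^c$, then $\operatorname{Ind}U$ is irreducible, and the two eigenspaces of each $c_v$ have equal dimension.

Otherwise the constituents of $\operatorname{Ind}U$ are the two extensions of $U$ to $G_{F^+}$. Conjugation by $c_v$ exchanges $G_L$ and $G_{L^c}$, and so it exchanges the two subalgebras above. Thus $\bar r_a$ and $\bar r_b$ have the same dimension $j\ge\kappa$. After identifying the two tensor factors suitably, $c_v$ acts as plus or minus the map that swaps them. Its eigenspaces have dimensions $j(j\pm1)/2$, and $(j-1)/2j\ge(\kappa-1)/2\kappa$. ∎

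*Proof of Cor. 1.2.3.* Apply Thm. 1.2.1 to the exact sequence
$$H_c^i(X_K,V)\to H^i(X_K,V)\to H^i(\partial X_K,V)\to H_c^{i+1}(X_K,V).\qquad∎$$

## References

[AB] A. Ash and A. Borel, *Generalized modular symbols*, in Lecture Notes in Math. 1447, 1990.

[ABFG] M. Abért, N. Bergeron, M. Frączyk and D. Gaboriau, *On homology torsion growth*, arXiv:2106.13051.

[ACC+] P. Allen, F. Calegari, A. Caraiani, T. Gee, D. Helm, B. Le Hung, J. Newton, P. Scholze, R. Taylor and J. Thorne, *Potential automorphy over CM fields*, Ann. of Math. 197 (2023).

[AHTW] L. A'Campo, B. Hevesi, J. Thorne and D. Whitmore, *Local-global compatibility of automorphic Galois representations over CM fields at $p$*, arXiv:2607.11763.

[BC] J. Bellaïche and G. Chenevier, *Families of Galois representations and Selmer groups*, Astérisque 324 (2009).

[BS] A. Borel and J.-P. Serre, *Corners and arithmetic groups*, Comment. Math. Helv. 48 (1973).

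[CG] F. Calegari and D. Geraghty, *Modularity lifting beyond the Taylor–Wiles method*, Invent. Math. 211 (2018).

[Che] G. Chenevier, *The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings*, in LMS Lecture Note Ser. 414, 2014.

[CN] A. Caraiani and J. Newton, *On the modularity of elliptic curves over imaginary quadratic fields*, arXiv:2301.10509.

[CS] A. Caraiani and P. Scholze, *On the generic part of the cohomology of non-compact unitary Shimura varieties*, Ann. of Math. 199 (2024).

[DF] V. Drensky and E. Formanek, *Polynomial identity rings*, Birkhäuser, 2004.

[DT] A. Dotto and J. Thorne, *On the modularity of residually reducible Galois representations of rank 2*, arXiv:2610.41764.

[Kos] T. Koshikawa, *On the generic part of the cohomology of local and global Shimura varieties*, arXiv:2106.10602.

[Nek] J. Nekovář, *Selmer complexes*, Astérisque 310 (2006).

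[NT] J. Newton and J. Thorne, *Torsion Galois representations over CM fields and Hecke algebras in the derived category*, Forum Math. Sigma 4 (2016).

[Rib] K. Ribet, *A modular construction of unramified $p$-extensions of $\mathbb Q(\mu_p)$*, Invent. Math. 34 (1976).

[Vig96] M.-F. Vignéras, *Représentations $l$-modulaires d'un groupe réductif $p$-adique avec $l\ne p$*, Progr. Math. 137, 1996.

[Vig98] M.-F. Vignéras, *Induced $R$-representations of $p$-adic reductive groups*, Selecta Math. 4 (1998).

[VZ] D. Vogan and G. Zuckerman, *Unitary representations with non-zero cohomology*, Compositio Math. 53 (1984).

[Wal] N. Wallach, *On the constant term of a square integrable automorphic form*, in Operator algebras and group representations II, Pitman, 1984.

[Wil] A. Wiles, *The Iwasawa conjecture for totally real fields*, Ann. of Math. 131 (1990).
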